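\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem*{fgproblem}{Finite generation problem for division rings}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\fr}[2]{#1_k\langle #2\rangle}

\begin{document}

\title[Finitely generated division rings]{Infinite division rings can have finitely generated multiplicative groups}
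\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Embedding theorems of Boone--Higman type place a given object inside a simple one that satisfies a finiteness condition. For division rings the first obstacle is a question of Latyshev: can an infinite division ring be finitely generated as a ring? We answer it positively. Every countable division ring embeds in a division ring that is generated by two elements as a ring, and whose multiplicative group is also generated by two elements. Any countable field occurs as the center of such a division ring. As consequences we obtain infinite, finitely generated, split sharply $2$-transitive groups in every characteristic, and infinite, finitely generated, simple Kazhdan groups of the form $\PSL_m(D)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The Boone--Higman conjecture belongs to a line of results in which a group is embedded in a simple group satisfying a finiteness condition. At the level of finite generation, every countable group embeds in a finitely generated simple group \cite{Hall}, and two generators suffice \cite{Schupp}. At the level of finite presentation, Boone and Higman asked whether an unsolvable word problem is the only obstruction \cite{BH}. Belk, Bleak, Matucci, and Zaremsky embedded all hyperbolic groups in finitely presented simple groups \cite{BBMZ}. A recent preprint of OpenAI proves the full conjecture, by way of simple algebras and $2$-transitive affine actions \cite{OAI}.

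For division rings, which are simple in the strongest sense, the corresponding line of results has been blocked at the level of finite generation by the following problem.

\begin{fgproblem}
Is there an infinite division ring that is finitely generated as a ring? Is there one whose multiplicative group is finitely generated?
\end{fgproblem}

It matters here which operations are allowed. If we may add, subtract, multiply, and invert, then Cohn showed that every countable division ring embeds in a finitely generated one \cite[Section~5.5]{CohnSkew}. The first question forbids inversion, and the second forbids addition and subtraction. A positive answer to the second implies a positive answer to the first.

The first question is usually attributed to Latyshev; see \cite{Dniester,Smok}. For commutative fields both answers are negative, since a field that is finitely generated as a ring is finite. The multiplicative group of an infinite division ring is also not finitely generated when the division ring has finite dimension over its center \cite{AM}, and this has been conjectured to hold in general; see the survey \cite{HMM}. In the other direction, the search for an example is one of the motivations for the small cancellation theory of rings developed by Atkarskaya, Kanel-Belov, Plotkin, and Rips \cite{AKPR1,AKPR2}. Their program is modeled on the construction of exotic groups as limits of hyperbolic groups. To the best of our knowledge, both questions have remained open.

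\subsection{Statement of results and background}\label{ssec:statement}

Our main theorem answers both questions. We write $D^\times$ for the multiplicative group of a division ring $D$. A set \textbf{generates $D$ as a ring} if every element of $D$ is a noncommutative polynomial in the set with integer coefficients.

\begin{mainthm}\label{thm:main}
Let $k$ be a countable field and let $E$ be a countable division $k$-algebra. Then $E$ embeds, as a $k$-algebra, in a division ring $D$ such that:
\begin{enumerate}
\item the group $D^\times$ is generated by two elements;
\item $D$ is generated as a ring by two elements;
\item the center of $D$ is $k$, and $D$ contains an element transcendental over $k$.
\end{enumerate}
\end{mainthm}

Every division ring is an algebra over its prime field, so the theorem applies to all countable division rings. Countability is clearly necessary. The number two is optimal in both (i) and (ii), because one generator would force $D$ to be commutative. Varying $k$ gives continuum many pairwise non-isomorphic examples in each characteristic.

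Theorem~\ref{thm:main} also shows that Zariski's lemma fails for division algebras over every countable field. Over an uncountable field, a division algebra that is finitely generated as an algebra must be algebraic \cite{Amitsur}. Our examples are not algebraic over their centers, so they have no bearing on the Kurosh problem.

We turn to the consequences for groups. An action is \textbf{sharply $2$-transitive} if it is free and transitive on ordered pairs of distinct points. A group with such an action is \textbf{split} if it has a nontrivial abelian normal subgroup. The classical examples are the affine groups $D\rtimes D^\times$, which are split. Andr\'e and Guirardel constructed the first infinite, finitely generated, sharply $2$-transitive groups \cite{AG}, and theirs are not split. We know of no earlier example of the following kind.

\begin{maincor}\label{cor:sharp}
In every characteristic there is an infinite division ring $D$ such that the split sharply $2$-transitive group $D\rtimes D^\times$ is finitely generated, and $\GL_n(D)$ is finitely generated for all $n\geq1$.
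\end{maincor}

Over a commutative field, a finitely generated linear group is residually finite by Malcev's theorem, so it cannot be infinite and simple. Over division rings the classical simple groups themselves can be finitely generated, and they can serve as targets for embeddings.

\begin{maincor}\label{cor:simple}
Let $n\geq2$, and let $G$ be a countable group of invertible $n\times n$ matrices over a division ring. Then there is a division ring $D$ such that $G$ embeds in $\PSL_{n+1}(D)$, and this group is infinite, simple, finitely generated, and has Kazhdan's property~\textup{(T)}.
\end{maincor}

\subsection{Outline of the proof}\label{ssec:outline}

The basic difficulty is a regress. Adjoining inverses to a finitely generated ring requires new generators, and these create new elements that must be inverted. We stop the regress in two steps. The first constructs a division ring that is finitely generated with the help of an automorphism.

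\begin{mainthm}\label{thm:orbit}
Let $k$ and $E$ be as in Theorem~\ref{thm:main}. There are a countable division $k$-algebra $\Delta\supseteq E$, a $k$-algebra automorphism $\varphi$ of $\Delta$, and a nonzero $x\in\Delta$ with the following properties. Let $M$ be the multiplicative monoid generated by the elements $\varphi^i(x)$, $i\in\Z$.
\begin{enumerate}[label=\textup{($\Delta$\arabic*)}]
\item Every nonzero $c\in\Delta$ can be written as $c=m_1m_2^{-1}$ and as $c=m_3-m_4$, with $m_1,\dots,m_4\in M$.
\item If $r\geq1$ and $f_0,\dots,f_r\in\Delta$ satisfy $f_0f_r\neq0$, then the equation
\[
f_0z+f_1\varphi(z)+\dots+f_r\varphi^r(z)=0
\]
has a nonzero solution $z\in\Delta$.
\end{enumerate}
\end{mainthm}

We build $\varphi$ by extending partial automorphisms. At each stage we keep two infinite supplies of words in the orbit of $x$, one free over the domain of the partial automorphism and one free over its range. We can then express a prescribed element using one word from each supply, without disturbing any earlier choice.

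The second step makes $\varphi$ inner, by passing to the skew polynomial ring $\Delta[t;\varphi]$ and its division ring of fractions. This appears to restart the regress, since every nonzero polynomial must now be inverted. However, ($\Delta$2) implies that every nonzero polynomial is a product of constants and copies of just two polynomials, $t$ and $t-1$.

\begin{mainthm}\label{thm:fractions}
If $\Delta$, $\varphi$, and $x$ satisfy \textup{($\Delta$1)} and \textup{($\Delta$2)}, then the division ring of fractions $D$ of $\Delta[t;\varphi]$ is generated by two elements as a ring, and $D^\times$ is generated by two elements as a group.
\end{mainthm}

Several ingredients are classical. Free fields and amalgamation of division rings are due to Cohn, who also used amalgams of copies of a division ring to extend partial automorphisms \cite{Cohn71,CohnSkew}. Encoding countably many elements in a free subgroup of a two-generator group goes back to Higman, Neumann, and Neumann \cite{HNN}. Our relations involve the two extreme members of a segment of an orbit, as in Magnus's staggered presentations. The use of linear differential or difference equations to produce a principal ideal domain with only one simple module is due to Cozzens \cite{Cozzens}. A mapping torus is also the source of finiteness in \cite{OAI}. Our contribution is to obtain ($\Delta$1) and ($\Delta$2) simultaneously, and to observe that together they give finite generation.

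\subsection{Open questions}\label{ssec:open}

We prove finite generation only. The construction imposes infinitely many relations, and it leaves the following form of the Boone--Higman conjecture open.

\begin{question}
Does every division ring that is finitely generated as a division ring, and has solvable word problem, embed in a division ring that is finitely presented as a ring?
\end{question}

An intermediate step would be an analog of Thompson's theorem for groups \cite{Thompson}. Our method would need an effective form of amalgamation for this.

\begin{question}
If $E$ is computable, can the division ring in Theorem~\ref{thm:main} be chosen to have solvable word problem?
\end{question}

The groups $D^\times$ that we construct have abelianization $\Z^2$; see Remark~\ref{rmk:ab}.

\begin{question}
Can the multiplicative group of an infinite division ring be finitely generated and perfect? Can it be finitely presented?
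\end{question}

Section~\ref{sec:free} collects what we need about free families. Section~\ref{sec:orbit} proves Theorem~\ref{thm:orbit}, and Section~\ref{sec:fractions} proves Theorems~\ref{thm:fractions} and~\ref{thm:main}. The two corollaries are deduced in Section~\ref{sec:groups}.

\section{Free families in division rings}\label{sec:free}

From now on $k$ is a fixed countable field. All division rings are $k$-algebras, all division subrings contain $k$, and all homomorphisms are $k$-linear. If $C\leq L$ are division rings and $X$ is a family of elements of $L$, then $C(X)$ denotes the division subring generated by $C$ and $X$. It is countable if $C$ and $X$ are, so all the extensions of countable division rings by countable families below may be taken to be countable.

\subsection{Theorems of Cohn and Lewin}\label{ssec:cohn}

An $n\times n$ matrix over a ring is \textbf{full} if it is not the product of an $n\times(n-1)$ matrix and an $(n-1)\times n$ matrix over that ring. We will repeatedly use the following observation: a square matrix that becomes invertible under some homomorphism to a division ring is full.

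For a division ring $C$ and a set $X$ of indeterminates, let $\fr{C}{X}$ be the coproduct over $k$ of $C$ and the free algebra $k\langle X\rangle$. Thus the indeterminates commute with $k$ and satisfy no other relations. The next theorem can be found in \cite[Sections~4.5, 5.3, and~5.4]{CohnSkew}.

\begin{theorem}[Cohn]\label{thm:cohn}\leavevmode
\begin{enumerate}
\item If $C$ is a common division subring of $L_1$ and $L_2$, then there is a division ring into which $L_1$ and $L_2$ embed by maps that agree on $C$.
\item The ring $\fr{C}{X}$ embeds in a division ring $\mathcal U$, generated by $C$ and $X$, over which every full matrix is invertible. Any homomorphism from $\fr{C}{X}$ to a division ring that makes all full matrices invertible extends to an embedding of $\mathcal U$.
\end{enumerate}
\end{theorem}

We call a division ring as in (i) an \textbf{amalgam} of $L_1$ and $L_2$ over $C$.

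If $F$ is a group with a bi-invariant total order, let $k((F))$ be the Malcev--Neumann division ring of formal series with well-ordered support. Free groups admit such orders.

\begin{theorem}[Lewin \cite{Lewin}]\label{thm:lewin}
Let $F$ be a free group with a bi-invariant total order. Then every full matrix over the group algebra $kF$ is invertible over $k((F))$.
\end{theorem}

\subsection{Free families}\label{ssec:families}

\begin{definition}[Free family]
Let $C\leq L$ be division rings. A family $X$ of elements of $L$ is \textbf{free over $C$} if the evaluation homomorphism $\fr{C}{X}\to L$ takes every full matrix to an invertible matrix.
\end{definition}

Here we use the same letter for a family and for the corresponding set of indeterminates. Invertibility of a matrix over a division ring is unaffected by enlarging the division ring, so freeness depends only on $C(X)$. By Theorem~\ref{thm:cohn}(ii), every division ring has an extension containing a free family with any prescribed index set.

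\begin{lemma}\label{lem:free}
Let $X$ and $Y$ be families in an extension $L$ of $C$.
\begin{enumerate}
\item \textup{(Uniqueness)} Let $p\colon C\to C'$ be an isomorphism. If $X$ is free over $C$, and $X'$ is free over $C'$ with the same index set, then $p$ extends to an isomorphism $C(X)\to C'(X')$ taking $X$ to $X'$.
\item \textup{(Restriction)} If $X$ is free over $C$, then it is free over every division subring of $C$.
\item \textup{(Transitivity)} The family $X\sqcup Y$ is free over $C$ if and only if $X$ is free over $C$ and $Y$ is free over $C(X)$.
\item \textup{(Substitution)} Let $\theta$ be an automorphism of $\fr{C}{X}$ fixing $C$ pointwise. If $X$ is free over $C$, then the family $\theta(X)$, evaluated in $L$, is free over $C$, and $C(\theta(X))=C(X)$.
\item The members of a free family over $C$ are nonzero and distinct, and they commute with no element of $C\setminus k$.
\end{enumerate}
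\end{lemma}

\begin{proof}
Statement (i) follows from Theorem~\ref{thm:cohn}(ii), which identifies $C(X)$ with $\mathcal U$.

For (ii), let $C_0\leq C$ and let $P$ be a full matrix over $\fr{(C_0)}{X}$. Choose an extension $C_0(X')$ with $X'$ free over $C_0$, and let $N$ be an amalgam of $C$ and $C_0(X')$ over $C_0$. The homomorphism $\fr{C}{X}\to N$ given by $X\mapsto X'$ makes $P$ invertible. Thus $P$ is full over $\fr{C}{X}$, and so it is invertible over $L$.

For (iii), suppose first that $X$ is free over $C$ and $Y$ is free over $C(X)$. Let $P$ be a full matrix over $\fr{C}{X\sqcup Y}$, and choose an extension $N$ of $C$ containing a free family $X'\sqcup Y'$. A full matrix over $\fr{C}{X}$ remains full over $\fr{C}{X\sqcup Y}$, because there is a retraction sending $Y$ to $0$. Hence $X'$ is free over $C$. By (i), there is a homomorphism $\fr{C(X)}{Y}\to N$ fixing $C$ with $X\mapsto X'$ and $Y\mapsto Y'$. It makes the image of $P$ invertible. That image is therefore full over $\fr{C(X)}{Y}$, and so it is invertible over $L$. This proves that $X\sqcup Y$ is free over $C$.

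Conversely, suppose $X\sqcup Y$ is free over $C$. Choose $X'$ free over $C$ and then $Y'$ free over $C(X')$. We have just shown that $X'\sqcup Y'$ is free over $C$. The isomorphism $C(X,Y)\to C(X',Y')$ from (i) now gives the conclusion.

For (iv), the automorphism $\theta$ preserves fullness, and the value of a matrix $P$ at $\theta(X)$ is the value of $\theta(P)$ at $X$. The equality of division rings holds because $\theta$ is surjective.

For (v), a nonzero element of $\fr{C}{X}$ is a full $1\times1$ matrix, so evaluation is injective. If $c\in C\setminus k$ and $\xi$ is an indeterminate, then $c\xi-\xi c\neq0$, since $c\otimes1\neq1\otimes c$ in $C\otimes_kC$.
\end{proof}

\subsection{Two sources of free families}\label{ssec:sources}

The first lemma lets us amalgamate while keeping a free family on each side.

\begin{lemma}\label{lem:amalgam}
Let $C$ be a common division subring of $L_1$ and $L_2$. For $i=1,2$, let $X_i$ be a family in $L_i$ that is free over $C$. Then there is an amalgam of $L_1$ and $L_2$ over $C$ in which $X_1$ is free over $L_2$ and $X_2$ is free over $L_1$.
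\end{lemma}

\begin{proof}
Form extensions $L_1(X_2')$ and $L_2(X_1')$, where $X_2'$ is free over $L_1$, the family $X_1'$ is free over $L_2$, and each $X_i'$ has the same index set as $X_i$. By restriction and transitivity, both $X_1\sqcup X_2'$ and $X_1'\sqcup X_2$ are free over $C$. By uniqueness there is an isomorphism
\[
C(X_1,X_2')\longrightarrow C(X_1',X_2)
\]
fixing $C$ with $X_1\mapsto X_1'$ and $X_2'\mapsto X_2$. Amalgamate $L_1(X_2')$ and $L_2(X_1')$ along this isomorphism.
\end{proof}

The second lemma finds infinitely many independent words in two letters. It has no commutative analog, and it is the reason that a single orbit can satisfy infinitely many requirements.

\begin{lemma}\label{lem:words}
If the pair $(a,b)$ is free over $k$, then the sequence $(b^nab^n)_{n\geq0}$ is free over $k$.
\end{lemma}

\begin{proof}
We first note that if $H$ is a bi-ordered free group with basis $X$, then $X$ is free over $k$ in $k((H))$. Indeed, a full matrix over $k\langle X\rangle$ is invertible over the division ring $\mathcal U$ of Theorem~\ref{thm:cohn}(ii). The map $k\langle X\rangle\to\mathcal U$ factors through $kH$, so the matrix is full over $kH$, and Theorem~\ref{thm:lewin} applies.

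By uniqueness, we may therefore assume that $\{a,b\}$ is a basis of a bi-ordered free group $F$, viewed inside $k((F))$. The elements $b^nab^n$ freely generate a subgroup $H\leq F$. To see this, expand a nonempty reduced word in these elements. Two consecutive letters $a^{\pm1}$ with opposite exponents are separated by a nonzero power of $b$, so none of them cancel. Now apply the first paragraph to $H$ with the induced order, noting that $k((H))\subseteq k((F))$.
\end{proof}

\section{A division ring generated by one orbit}\label{sec:orbit}

In this section we prove Theorem~\ref{thm:orbit}. The division ring $\Delta$ will be an increasing union of division rings equipped with partial automorphisms.

\subsection{Stages}\label{ssec:stages}

\begin{definition}[Monomial, stage]
Let $L$ be a countable division ring, let $p\colon A\to B$ be an isomorphism between division subrings of $L$, and let $x\in L$ be nonzero. A \textbf{monomial} is a finite product of those iterates $p^i(x)$, $i\in\Z$, that are defined. We call $(L,A,B,p,x)$ a \textbf{stage} if there are two infinite sequences of monomials
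\[
U=(u_0,u_1,\dots)\qquad\text{and}\qquad V=(v_0,v_1,\dots)
\]
such that $U$ is free over $A$ and $V$ is free over $B$.
\end{definition}

We impose no condition on how $U$ and $V$ are related to each other. A stage $(L',A',B',p',x)$ \textbf{extends} $(L,A,B,p,x)$ if $L\leq L'$ and $p'$ extends $p$. In that case $A\leq A'$ and $B\leq B'$, and monomials remain monomials. The \textbf{reverse} $(L,B,A,p^{-1},x)$ of a stage is again a stage, with the same monomials.

\begin{lemma}[Getting started]\label{lem:start}
Every countable division ring $E$ is contained in the division ring of some stage.
\end{lemma}

\begin{proof}
Let $L=E(a,b)$, where $(a,b)$ is free over $E$ and hence over $k$. Put $A=k(a)$, $B=k(b)$, and $x=a$, and let $p\colon A\to B$ be the isomorphism with $p(a)=b$. Every product of copies of $a$ and $b$ is a monomial. The sequence in Lemma~\ref{lem:words} begins with $a$, so by transitivity $(b^nab^n)_{n\geq1}$ is free over $A$. Symmetrically, $(a^nba^n)_{n\geq1}$ is free over $B$.
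\end{proof}

\subsection{Two ways to extend a stage}\label{ssec:extend}

The next lemma is the heart of the construction.

\begin{lemma}[Recording an element]\label{lem:record}
Let $(L,A,B,p,x)$ be a stage and let $c\in B$ be nonzero. Then there is an extension $(L',A',B',p',x)$ with $A'=L$ in which
\[
c=m_1m_2^{-1}=m_3-m_4
\]
for some monomials $m_1,\dots,m_4$.
\end{lemma}

\begin{proof}
Let $U$ and $V$ be as in the definition of a stage. Choose a division ring $L^*$ containing $B$ and an isomorphism $q\colon L\to L^*$ extending $p$. (Take a second copy of $L$ and identify its copy of $A$ with $B$ by means of $p$.) Put $u_n^*=q(u_n)$. Since $U$ is free over $A$, the sequence
\[
(u_0^*,\;u_1^*,\;u_2^*,\;u_3^*,\dots)
\]
is free over $B$ in $L^*$. Since $V$ is free over $B$ and $c$ is a unit of $B$, Lemma~\ref{lem:free}(iv) shows that the sequence
\[
(cv_0,\;c+v_1,\;v_2,\;v_3,\dots)
\]
is free over $B$ in $L$.

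Let $C=B(cv_0,c+v_1)\leq L$. By uniqueness we can identify $B(u_0^*,u_1^*)\leq L^*$ with $C$, by an isomorphism that fixes $B$, in such a way that
\begin{equation}\label{eq:record}
u_0^*=cv_0\qquad\text{and}\qquad u_1^*=c+v_1.
\end{equation}
By transitivity, $(u_n^*)_{n\geq2}$ is free over $C$ in $L^*$, and $(v_n)_{n\geq2}$ is free over $C$ in $L$. Lemma~\ref{lem:amalgam} gives a countable amalgam $L'$ of $L$ and $L^*$ over $C$ in which
\begin{equation}\label{eq:supplies}
(u_n^*)_{n\geq2}\text{ is free over }L,\qquad (v_n)_{n\geq2}\text{ is free over }L^*.
\end{equation}

Put $A'=L$, $B'=L^*$, and $p'=q$. The two copies of $B$ are identified in $L'$, so $p'$ extends $p$. Each $v_n$ is still a monomial. Each $u_n$ is a product of iterates $p^i(x)$, so $u_n^*=p'(u_n)$ is the product of the corresponding iterates $(p')^{i+1}(x)$ and is also a monomial. Thus \eqref{eq:supplies} says that $(L',A',B',p',x)$ is a stage. Finally, \eqref{eq:record} gives $c=u_0^*v_0^{-1}=u_1^*-v_1$.
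\end{proof}

Applying this lemma with $c=1$ to the reverse of a stage, and then reversing again, we see that every stage also has an extension with $B'=L$.

\begin{lemma}[Solving an equation]\label{lem:solve}
Let $(L,A,B,p,x)$ be a stage, let $r\geq1$, and let $f_0,\dots,f_r\in B$ satisfy $f_0f_r\neq0$. Then there is an extension $(L',A',B',p',x)$ containing elements $z_0,\dots,z_r$ such that $(z_0,\dots,z_{r-1})$ is free over $L$, we have $p'(z_i)=z_{i+1}$ for $0\leq i<r$, and
\[
f_0z_0+f_1z_1+\dots+f_rz_r=0.
\]
\end{lemma}

\begin{proof}
Let $L'=L(Z)$, where $Z=(z_0,\dots,z_{r-1})$ is free over $L$, and define
\[
z_r=-f_r^{-1}(f_0z_0+\dots+f_{r-1}z_{r-1}).
\]
By restriction, $Z$ is free over both $A$ and $B$. Since $f_0\neq0$, the substitution $(z_0,\dots,z_{r-1})\mapsto(z_1,\dots,z_r)$ is an invertible linear change of variables with coefficients in $B$, so it defines an automorphism of $\fr{B}{Z}$. By Lemma~\ref{lem:free}(iv), the family $(z_1,\dots,z_r)$ is free over $B$, and $B(z_1,\dots,z_r)=B(Z)$. By uniqueness, $p$ extends to an isomorphism $p'$ from $A'=A(Z)$ to $B'=B(Z)$ with $p'(z_i)=z_{i+1}$.

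It remains to check that we have a stage. Let $U$ and $V$ be the sequences for the original stage. Since $A(U)\leq L$, the family $Z$ is free over $A(U)$. By transitivity $U\sqcup Z$ is free over $A$, and by transitivity again $U$ is free over $A(Z)=A'$. In the same way, $V$ is free over $B'$.
\end{proof}

\subsection{Passing to the limit}\label{ssec:limit}

We prove Theorem~\ref{thm:orbit} together with the following refinement, which will be used only to compute the center of $D$.

\begin{enumerate}[label=\textup{($\Delta$\arabic*)},start=3]
\item Given a finite set $S\subseteq\Delta$, the solution in ($\Delta$2) can be chosen so that $(z,\varphi(z),\dots,\varphi^{r-1}(z))$ is free over $k(S)$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:orbit} and \textup{($\Delta$3)}]
A \textbf{task} over a division ring $L$ is a tuple $(c;f_0,\dots,f_r)$ of elements of $L$ with $r\geq1$ and $cf_0f_r\neq0$. A countable division ring has countably many tasks.

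We construct stages $(L_n,A_n,B_n,p_n,x)$, each extending the previous one, starting with a stage from Lemma~\ref{lem:start} that has $E\leq L_0$. When $L_j$ is constructed, we enumerate its tasks. Fix a sequence of pairs of natural numbers $(j_n,l_n)$ with $j_n\leq n$ in which every pair occurs infinitely often. At step $n$, take the $l_n$th task $(c;f_0,\dots,f_r)$ over $L_{j_n}$ and make three successive extensions:
\begin{enumerate}
\item extend so that the range of the partial automorphism contains $L_n$, as explained after Lemma~\ref{lem:record};
\item apply Lemma~\ref{lem:solve} to $f_0,\dots,f_r$, which now lie in the range;
\item apply Lemma~\ref{lem:record} to $c$, which also lies in the range.
\end{enumerate}
The result is the next stage. The first extension ensures that $L_n\leq B_{n+1}$, and the third ensures that $L_n\leq A_{n+1}$.

Let $\Delta=\bigcup_nL_n$ and $\varphi=\bigcup_np_n$. The domains $A_n$ and the ranges $B_n$ both exhaust $\Delta$, so $\varphi$ is an automorphism. Every monomial of every stage belongs to the monoid $M$. Every task over $\Delta$ is a task over some $L_j$, and so it is treated at infinitely many steps. The third extension therefore gives ($\Delta$1), and the second gives ($\Delta$2) with $z=z_0$. For ($\Delta$3), use a step $n$ large enough that $S\subseteq L_n$, and apply restriction.
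\end{proof}

\section{Making the automorphism inner}\label{sec:fractions}

Throughout this section, $\Delta$, $\varphi$, and $x$ satisfy ($\Delta$1) and ($\Delta$2). Let $R=\Delta[t;\varphi]$ be the ring of polynomials $\sum f_it^i$ with coefficients in $\Delta$, with multiplication determined by $tc=\varphi(c)t$. This is a left and right principal ideal domain, so it has a division ring of fractions $D$, in which every element has the form $fg^{-1}$ with $f,g\in R$ \cite{Ore}. We write
\[
x_i=\varphi^i(x)=t^ixt^{-i}\qquad(i\in\Z).
\]

\subsection{Factoring polynomials}\label{ssec:factor}

\begin{lemma}\label{lem:factor}
Every nonzero element of $R$ is a product of elements of the set $\Delta^\times\cup\{t,\,t-1\}$. Consequently this set generates the group $D^\times$.
\end{lemma}

\begin{proof}
Let $f=\sum_{i=0}^rf_it^i$ with $f_r\neq0$. We induct on $r$, the case $r=0$ being trivial. Suppose $r\geq1$. If $f_0=0$, then $f=gt$ for some $g$ of degree $r-1$, and we are done. Otherwise, ($\Delta$2) provides $z\in\Delta^\times$ with $\sum_if_i\varphi^i(z)=0$. Then
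\[
fz=\sum_{i=0}^rf_i\varphi^i(z)\,t^i=\sum_{i=0}^rf_i\varphi^i(z)\,(t^i-1).
\]
Each $t^i-1$ is right divisible by $t-1$, so $fz=g(t-1)$ for some $g\in R$ of degree $r-1$. Thus $f=g(t-1)z^{-1}$, and the induction hypothesis applies to $g$.
\end{proof}

\subsection{Two generators}\label{ssec:two}

The following two propositions together prove Theorem~\ref{thm:fractions}.

\begin{proposition}\label{prop:group}
The group $D^\times$ is generated by two elements, and $\Delta^\times$ is contained in its commutator subgroup.
\end{proposition}

\begin{proof}
By ($\Delta$2), there is $z\in\Delta^\times$ with $\varphi(z)=xz$. Put $u=z(t-1)$. Then $tut^{-1}=\varphi(z)(t-1)=xu$, and so
\[
x=tut^{-1}u^{-1}.
\]
Hence the group $\langle t,u\rangle$ contains every $x_i$. These elements generate $\Delta^\times$ by ($\Delta$1). In particular $\langle t,u\rangle$ contains $z$, so it contains $t-1=z^{-1}u$. By Lemma~\ref{lem:factor} it equals $D^\times$. The last assertion holds because each $x_i$ is a commutator.
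\end{proof}

\begin{proposition}\label{prop:ring}
The ring $D$ is generated by two elements.
\end{proposition}

\begin{proof}
By ($\Delta$1), the elements $x_i$ generate $\Delta$ as a ring. Choose $N\geq0$ so that $x^{-1}$ is a polynomial with integer coefficients in $x_{-N},\dots,x_N$. Put
\[
b=x_{-N}\,t^{-2N-1}(t-1)^{-1},
\]
and let $T$ be the subring generated by $t$ and $b$. For $0\leq i\leq2N$ we have
\[
x_{i-N}=t^i\,b\,(t-1)\,t^{2N+1-i}\in T,
\]
so $x^{-1}\in T$. Therefore $T$ contains
\[
w=x^{-1}t^Nb=t^{-N-1}(t-1)^{-1},
\]
and hence also $t^{-1}=w(t-1)t^N$ and $(t-1)^{-1}=wt^{N+1}$. It follows that $T$ contains every $x_i$, and thus all of $\Delta$. Now $T$ contains the set $\Delta^\times\cup\{t,t-1\}$ together with the inverses of its elements. By Lemma~\ref{lem:factor}, $T=D$.
\end{proof}

\begin{remark}\label{rmk:ab}
The lowest and highest degrees occurring in a nonzero polynomial are additive under multiplication. They therefore extend to a homomorphism $D^\times\to\Z^2$, which sends $t$ to $(1,1)$ and $u$ to $(0,1)$. Since $t$ and $u$ generate $D^\times$, this homomorphism is the abelianization.
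\end{remark}

\subsection{The center}\label{ssec:center}

\begin{proposition}\label{prop:center}
If \textup{($\Delta$3)} also holds, then the center of $D$ is $k$.
\end{proposition}

\begin{proof}
The field $k$ is central in $\Delta$ and fixed by $\varphi$, so it is central in $D$. For the converse, embed $D$ in the division ring $\Delta((t;\varphi))$ of skew Laurent series, and let $d=\sum_id_it^i$ be central in $D$. Comparing coefficients in $cd=dc$ gives
\begin{equation}\label{eq:center}
cd_i=d_i\,\varphi^i(c)\qquad\text{for all }c\in\Delta\text{ and }i\in\Z.
\end{equation}
Fix $i$ with $d_i\neq0$, and let $r=\max(|i|,1)$. By ($\Delta$3), there is an element $z$ that is free over $k(d_i)$ and satisfies $\varphi^r(z)=z$. Then $\varphi^i(z)=z$, so \eqref{eq:center} says that $z$ commutes with $d_i$. By Lemma~\ref{lem:free}(v), we have $d_i\in k$. Now \eqref{eq:center} says that $\varphi^i$ is the identity.

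Apply ($\Delta$3) once more, this time to the equation $\varphi^{r+1}(y)=y$. It gives $y\in\Delta$ such that $y$ and $\varphi^r(y)$ belong to a free family and are therefore distinct. So $\varphi^r$ is not the identity, which forces $i=0$. Hence $d=d_0\in k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Section~\ref{sec:orbit} provides $\Delta\supseteq E$, $\varphi$, and $x$ satisfying ($\Delta$1)--($\Delta$3). Let $D$ be the division ring of fractions of $\Delta[t;\varphi]$. Statements (i) and (ii) are Propositions~\ref{prop:group} and~\ref{prop:ring}. The center of $D$ is $k$ by Proposition~\ref{prop:center}, and $t$ is transcendental over $k$.
\end{proof}

\section{Consequences for groups}\label{sec:groups}

For $i\neq j$, let $e_{ij}(d)$ be the elementary matrix with entry $d$ in position $(i,j)$, and let $\SL_m(D)$ be the subgroup of $\GL_m(D)$ that these matrices generate. Gaussian elimination shows that $\GL_m(D)$ is generated by $\SL_m(D)$ and the matrices $\diag(d,1,\dots,1)$ with $d\in D^\times$. We use two theorems of Dieudonn\'e \cite{Dieudonne}, for $m\geq3$. First, $\diag(d,1,\dots,1)$ lies in $\SL_m(D)$ if and only if $d$ lies in the commutator subgroup of $D^\times$. Second, the quotient $\PSL_m(D)$ of $\SL_m(D)$ by its center is simple. This center consists of scalar matrices.

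\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
Apply Theorem~\ref{thm:main} with $E=k$ the prime field of the given characteristic, and let $t$ and $u$ generate $D^\times$. The group $D\rtimes D^\times$ acts sharply $2$-transitively on $D$ by the maps $y\mapsto cy+d$, and the translations form an abelian normal subgroup. All nontrivial translations are conjugate under $D^\times$. So the group is generated by
\[
y\mapsto ty,\qquad y\mapsto uy,\qquad y\mapsto y+1.
\]
Similarly, for $n\geq2$ and $d\neq0$, the matrix $e_{12}(d)$ is the conjugate of $e_{12}(1)$ by $\diag(d,1,\dots,1)$. Thus $\GL_n(D)$ is generated by the permutation matrices together with $e_{12}(1)$, $\diag(t,1,\dots,1)$, and $\diag(u,1,\dots,1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:simple}]
The entries of the matrices in $G$ generate a countable division ring $E$. Take $k$ to be its prime field, construct $E\leq\Delta\leq D$ as above, and put $m=n+1$. By Proposition~\ref{prop:group}, the group $E^\times$ lies in the commutator subgroup of $D^\times$. Hence $g\mapsto\diag(g,1)$ maps $\GL_n(E)$ into $\SL_m(D)$. Its image contains no nontrivial scalar matrix, so $G$ embeds in the simple group $\PSL_m(D)$. This group is infinite, since it contains a copy of the additive group of $D$.

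Let $t$ and $b$ generate $D$ as a ring. For distinct indices $i,j,l$ we have
\[
e_{ij}(c)\,e_{ij}(d)=e_{ij}(c+d)\qquad\text{and}\qquad[e_{ij}(c),e_{jl}(d)]=e_{il}(cd).
\]
Since $m\geq3$, it follows that the matrices $e_{ij}(1)$, $e_{ij}(t)$, and $e_{ij}(b)$ generate $\SL_m(D)$. Finally, Ershov and Jaikin-Zapirain proved that for $m\geq3$ the group generated by the $m\times m$ elementary matrices over any finitely generated unital ring has property~(T) \cite{EJ}. Both finite generation and property~(T) pass to the quotient $\PSL_m(D)$.
\end{proof}

\begin{remark}
For $k=\mathbb F_2$ the center of $D$ is $\mathbb F_2$, so $\SL_3(D)$ has trivial center. It is then itself an infinite, finitely generated, simple group of $3\times3$ matrices over a division ring.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AM} S.~Akbari and M.~Mahdavi-Hezavehi, \emph{Normal subgroups of $\GL_n(D)$ are not finitely generated}, Proc. Amer. Math. Soc. \textbf{128} (2000).

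\bibitem{Amitsur} S.~A. Amitsur, \emph{Algebras over infinite fields}, Proc. Amer. Math. Soc. \textbf{7} (1956).

\bibitem{AG} S.~Andr\'e and V.~Guirardel, \emph{Finitely generated simple sharply $2$-transitive groups}, Compos. Math. \textbf{160} (2024).

\bibitem{AKPR1} A.~Atkarskaya, A.~Kanel-Belov, E.~Plotkin, and E.~Rips, \emph{Construction of a quotient ring of $\Z_2\mathcal F$ in which a binomial $1+w$ is invertible using small cancellation methods}, Contemp. Math. \textbf{726}, Amer. Math. Soc., 2019.

\bibitem{AKPR2} A.~Atkarskaya, A.~Kanel-Belov, E.~Plotkin, and E.~Rips, \emph{Group-like small cancellation theory for rings}, Internat. J. Algebra Comput. \textbf{33} (2023).

\bibitem{BBMZ} J.~Belk, C.~Bleak, F.~Matucci, and M.~C.~B. Zaremsky, \emph{Hyperbolic groups satisfy the Boone--Higman conjecture}, arXiv:2309.06224.

\bibitem{BH} W.~W. Boone and G.~Higman, \emph{An algebraic characterization of groups with soluble word problem}, J. Austral. Math. Soc. \textbf{18} (1974).

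\bibitem{Cohn71} P.~M. Cohn, \emph{The embedding of firs in skew fields}, Proc. London Math. Soc. (3) \textbf{23} (1971).

\bibitem{CohnSkew} P.~M. Cohn, \emph{Skew Fields: Theory of General Division Rings}, Encyclopedia Math. Appl. \textbf{57}, Cambridge Univ. Press, 1995.

\bibitem{Cozzens} J.~H. Cozzens, \emph{Homological properties of the ring of differential polynomials}, Bull. Amer. Math. Soc. \textbf{76} (1970).

\bibitem{Dieudonne} J.~Dieudonn\'e, \emph{Les d\'eterminants sur un corps non commutatif}, Bull. Soc. Math. France \textbf{71} (1943).

\bibitem{EJ} M.~Ershov and A.~Jaikin-Zapirain, \emph{Property \textup{(T)} for noncommutative universal lattices}, Invent. Math. \textbf{179} (2010).

\bibitem{Dniester} V.~T. Filippov, V.~K. Kharchenko, and I.~P. Shestakov (eds.), \emph{Dniester Notebook: unsolved problems in the theory of rings and modules}, in Non-associative Algebra and its Applications, Chapman \& Hall/CRC, 2006.

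\bibitem{Hall} P.~Hall, \emph{On the embedding of a group in a join of given groups}, J. Austral. Math. Soc. \textbf{17} (1974).

\bibitem{HMM} R.~Hazrat, M.~Mahdavi-Hezavehi, and M.~Motiee, \emph{Multiplicative groups of division rings}, Math. Proc. R. Ir. Acad. \textbf{114A} (2014).

\bibitem{HNN} G.~Higman, B.~H. Neumann, and H.~Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. \textbf{24} (1949).

\bibitem{Lewin} J.~Lewin, \emph{Fields of fractions for group algebras of free groups}, Trans. Amer. Math. Soc. \textbf{192} (1974).

\bibitem{OAI} OpenAI, \emph{Finite algebraic envelopes and the Boone--Higman conjecture}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Ore} O.~Ore, \emph{Theory of non-commutative polynomials}, Ann. of Math. (2) \textbf{34} (1933).

\bibitem{Schupp} P.~E. Schupp, \emph{Embeddings into simple groups}, J. London Math. Soc. (2) \textbf{13} (1976).

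\bibitem{Smok} A.~Smoktunowicz, \emph{Some results in noncommutative ring theory}, International Congress of Mathematicians, Vol.~II, Eur. Math. Soc., 2006.

\bibitem{Thompson} R.~J. Thompson, \emph{Embeddings into finitely generated simple groups which preserve the word problem}, in Word Problems II, North-Holland, 1980.

\end{thebibliography}

\end{document}
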